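# Pattern redundancy is Θ(n^{1/3}), and profile maximum likelihood can be approximated to that order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the worst-case and average minimax redundancies of patterns of i.i.d. sequences are Θ(n^{1/3}). We give a deterministic polynomial-time algorithm for an exp(−O(n^{1/3}))-approximate profile maximum likelihood (PML) distribution, improving on exp(−O(√n log n)). We also reduce the error amplification of the PML plug-in estimator to exp(O(n^{1/3})). The proofs combine square-root companding with classical inequalities for permanents.

## 1. Problems and results

Draw n ≥ 2 independent samples from a distribution p on a countable alphabet. The *pattern* of the sample is obtained by relabelling the symbols in order of first appearance. The *profile* is φ = (φ_x)_{x≥1}, where φ_x is the number of symbols seen exactly x times. Let Φ_n be the set of profiles of size Σ xφ_x = n, and let P_p be the law of the profile.

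Logarithms are natural. C denotes an absolute constant and C_c a constant depending only on c. Both may change from line to line.

### Pattern redundancy

Let Ψ_p be the law of the pattern. The average and worst-case redundancies are

$$\bar R_n=\inf_Q\sup_p D_{\rm KL}(\Psi_p\|Q),\qquad \hat R_n=\inf_Q\sup_{p,\psi}\log\frac{\Psi_p(\psi)}{Q(\psi)} .$$

They measure the cost of universal compression, or of log-loss prediction, over an unknown alphabet. The known bounds are as follows (see also Shamir [3]).

| Source | Average | Worst case |
|---|---|---|
| Orlitsky, Santhanam, Zhang 2004 [2] | | Ω(n^{1/3}) and O(√n) |
| Acharya, Das, Orlitsky 2012 [4] | Ω(n^{1/3}) and O(n^{1/3} log² n) | |
| Acharya et al. 2013 [5] | O(n^{1/3} log^{4/3} n) | O(n^{1/3} log⁴ n) |
| Tang 2022 [6] | | O(n^{1/3} log^{4/3} n) |

We determine the order of both quantities.

**Theorem 1.** $\bar R_n\le \hat R_n\le Cn^{1/3}$. With the lower bound $\bar R_n=\Omega(n^{1/3})$ of [4], both are Θ(n^{1/3}).

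### Computing the PML

Given a class 𝒫 of distributions, q ∈ 𝒫 is a *β-approximate PML* for φ if P_q(φ) ≥ β sup_{p∈𝒫} P_p(φ). PML was introduced in [7].

Charikar, Shiragur and Sidford [8] achieved β = exp(−O(n^{2/3} log n)) in polynomial time. Anari, Charikar, Shiragur and Sidford improved this to exp(−O(√n log n)) [9]. They then obtained exp(−O(d log n)) [10], where d is the number of distinct observed counts, which can be of order √n. Charikar, Jiang, Shiragur and Sidford [11] reached the exponent n^{1/3} up to logarithms, but for a weaker notion in which q competes only with distributions from a coarse grid.

**Theorem 2.** Let 𝒫 be the class of all distributions on k symbols, where k ≤ ∞ is at least the number of observed symbols. Given φ ∈ Φ_n and k, a deterministic algorithm running in time polynomial in n outputs a β-approximate PML with

$$\beta=\exp\big(-C\min\{n^{1/3},\,d\log n\}\big).$$

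### Error amplification

Suppose some estimator of a symmetric property has error at most ε except with probability δ. Acharya, Das, Orlitsky and Suresh [12] showed that plugging in the PML gives error at most 2ε except with probability δe^{3√n}. Han and Shiragur [13] obtained δ^{1−c}exp(C_c n^{1/3+c}) at error (2+o(1))ε. Han [14] showed that the exponent cannot be lowered to n^{1/3−c}. We remove the factor n^c from the exponent.

**Theorem 3.** Let f map a class 𝒫 of distributions into a metric space. Suppose an estimator $\hat f(\varphi)$ satisfies $P_p(\operatorname{dist}(\hat f,f(p))>\varepsilon)\le\delta$ for all p ∈ 𝒫. Let $\hat p(\varphi)$ be a β-approximate PML in 𝒫. Then for all c ∈ (0,1) and p ∈ 𝒫,

$$P_p\big(\operatorname{dist}(f(\hat p),f(p))>2\varepsilon\big)\le\delta+\beta^{-1}\delta^{1-c}\exp(C_c\,n^{1/3}).$$

Theorems 1 and 3 both follow from one maximal inequality. An empty supremum is taken to be zero.

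**Theorem 4.** For all c ∈ (0,1), δ ∈ [0,1] and S ⊆ Φ_n,

$$\sum_{\varphi\in S}\ \sup_{q:\,P_q(S)\le\delta}P_q(\varphi)\le\delta^{1-c}\exp(C_c\,n^{1/3}).$$

### Method and credit

The starting point is the companding idea of Adler, Tang and Polyanskiy [1]. They quantize probabilities after applying a nonlinear map that behaves like a square root near zero. Decoding each bin to its centroid cancels the first-order KL loss, and the constraint Σp_i = 1 controls the total loss.

We use the compander λ ↦ √λ on the expected counts λ_i = np_i. For Theorem 4 we subdivide each cell and record, in each bin, one moment beyond the centroid. A cell containing m symbols then costs O(m^{0.3}), independently of n. Because 0.3 < 1/3, these costs sum to O(n^{1/3}) with no logarithm. For Theorem 2 we round a convex relaxation by centroid decoding and bound the KL loss cell by cell.

Several other ingredients come from earlier work:

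- Poissonization and splitting the means into intervals were used for profiles in [4, 5].
- Local moment matching is from [15].
- Sinkhorn scaling was applied to PML in [9].
- The Poisson mixture likelihood was identified as a relaxation of PML in [16, Appendix D.1], by an inequality that loses a factor k^k/k!.

Liang and Han [17] compare permutation mixtures with i.i.d. mixtures in χ² divergence. The comparisons needed here are pointwise.

## 2. Preliminaries

Write Po(λ;x) = e^{−λ}λ^x/x! and K(a,b) = a log(a/b) − a + b, with the usual conventions at zero. We use the elementary facts

$$\mathrm{Po}(\lambda;x)=\mathrm{Po}(x;x)\,e^{-K(x,\lambda)},\qquad K(a,b)\ge(\sqrt a-\sqrt b)^2. \tag{1}$$

The *cells* are the intervals I_u = [u², (u+1)²) for integers u ≥ 0. For λ ∈ [0,∞)^m and x ∈ {0,1,…}^m, put

$$F_\lambda(x)=\frac1{m!}\operatorname{per}\big[\mathrm{Po}(\lambda_i;x_j)\big]_{i,j\le m}.$$

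This is the law of independent Poisson variables with means λ_i, listed in uniformly random order.

**Lemma 5.** Let N ≥ 1. Consider the sequences (m_u)_{u≥1} of nonnegative integers with Σu²m_u ≤ N.

(a) Each satisfies Σ m_u^{0.3} ≤ 8N^{1/3}.

(b) There are at most exp(4N^{1/3}) of them.

*Proof.* Let U = N^{1/3}.

(a) For y > 0 we have m^{0.3} ≤ my + y^{−3/7}, as one sees by comparing m with y^{−10/7}. Use this with y = (u/U)² when u ≤ U. When u > U, use m_u^{0.3} ≤ m_u(u/U)². The sum is at most

$$N/U^2+\sum_{u\le U}(U/u)^{6/7}\le 8U.$$

(b) Let t = U^{−2}. The number of sequences is at most $e^{tN}\prod_u(1-e^{-tu^2})^{-1}$. Its logarithm is at most

$$U+\sum_{l\ge1}\frac1l\sum_{u\ge1}e^{-tlu^2}\le U+\frac{\sqrt\pi}{2}\,U\sum_{l\ge1}l^{-3/2}\le4U.\qquad∎$$

We use three classical theorems on m×m matrices.

- **Bregman [18].** A 0–1 matrix with column sums N_j has permanent at most $\prod_j (N_j!)^{1/N_j}$. The factor is 0 when N_j = 0.
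- **Egorychev and Falikman [19].** A doubly stochastic matrix has permanent at least m!/m^m ≥ e^{−m}.
- **Sinkhorn [20].** A positive matrix can be made doubly stochastic by multiplying its rows and columns by positive numbers.

The next lemma collects known consequences. Part (a) is a weak form of a bound of Soules [21]. Put ℓ(r) = 2 + log(1+r).

**Lemma 6.** Let A be a nonnegative m×m matrix.

(a) If column j has entries at most M_j > 0 and sum r_jM_j, then

$$\operatorname{per}A\le e^{-m}\prod_j M_j\,(r_j+\ell(r_j)).$$

The same holds with rows in place of columns.

(b) If A is positive and D is doubly stochastic, then

$$\log\operatorname{per}A\ge\log\frac{m!}{m^m}+\sum_{i,j}D_{ij}\log\frac{A_{ij}}{D_{ij}}.$$

*Proof.* (a) For N ≥ 1, the bound N! ≤ e√N (N/e)^N gives e(N!)^{1/N} ≤ Ne^y, where y = (1 + ½ log N)/N ≤ 1. Since e^y ≤ 1 + 2y on [0,1], we get e(N!)^{1/N} ≤ N + ℓ(N).

Take a random 0–1 matrix with independent entries of means A_{ij}/M_j. Its expected permanent is per A/∏M_j. Its column sums N_j are independent with means r_j. Apply Bregman's theorem, and then Jensen's inequality to the concave function N + ℓ(N).

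(b) Write A_{ij} = a_ib_jB_{ij} with B doubly stochastic. Since Σ D_{ij} log(B_{ij}/D_{ij}) ≤ 0, the sum in (b) is at most Σ log a_i + Σ log b_j = log(per A/per B). Now use per B ≥ m!/m^m. ∎

## 3. Quantizing one cell

**Lemma 7.** For all integers u, m ≥ 1 there are a partition of I_u^m into at most exp(Cm^{0.3}) classes and a positive function H on {0,1,…}^m with the following properties.

(i) F_λ(x) ≤ H(x)F_{λ′}(x) for all x, whenever λ and λ′ are in the same class.

(ii) Σ_x F_λ(x)H(x)^α ≤ exp(C_α m^{0.3}) for all λ ∈ I_u^m and α ≥ 1.

*Proof.* **Coordinates.** For a mean λ ∈ I_u and a count x, set

$$s=\frac u2\log\frac{\lambda}{u^2}\in[0,1),\qquad z=\frac{2(x-u^2)}u,\qquad \kappa(s)=u^2\big(e^{2s/u}-1-2s/u\big).$$

Then

$$\mathrm{Po}(\lambda;x)=\mathrm{Po}(u^2;x)\,e^{sz-\kappa(s)}. \tag{2}$$

For all real s we have 0 ≤ κ(s) ≤ e^{2|s|}, the upper bound following from the power series. Under Po(λ;·) we have E e^{tz} = e^{κ(s+t)−κ(s)}. Hence

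$$\mathbb E\,e^{t|z|}\le C_t\qquad(t\ge0), \tag{3}$$

uniformly in u and λ ∈ I_u.

**Classes.** Split [0,1) into b = ⌈m^{1/4}⌉ equal bins. Given (s_1,…,s_m), record three integers for each bin:

- the number of s_i in the bin;
- ⌊Σ(s_i−τ)⌋;
- ⌊Σ(s_i−τ)²⌋.

Here τ is the left endpoint of the bin, and the sums are over the s_i in the bin. Also record ⌊Σ_{i≤m} κ(s_i)⌋.

Vectors with the same record form a class. There are at most (m+1)^{3b}(8m+1) ≤ exp(Cm^{0.3}) classes.

Let s and s′ be in the same class. Suppose g has its first three derivatives bounded by A on [0,1]. A second-order Taylor expansion in each bin gives

$$\Big|\sum_i g(s_i)-\sum_i g(s_i')\Big|\le A\,(2b+m/b^3)\le CA\,m^{1/4}. \tag{4}$$

**Bounded z.** Put Z = (log m)/10, and let $W(s,z)=\operatorname{per}[e^{s_iz_j}]$ for z ∈ ℝ^m. Suppose first that all |z_j| ≤ Z. For positive weights v_j define

$$g(t)=\log\sum_jv_je^{tz_j},\qquad \gamma_j(t)=v_je^{tz_j-g(t)}.$$

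By Sinkhorn's theorem, we can choose the v_j so that the matrix [γ_j(s′_i)] is doubly stochastic. Its permanent is then at least e^{−m}.

The derivatives g′, g″, g‴ are the mean, variance and third central moment of a distribution on [−Z,Z]. So (4) holds with A = 8(1+Z)³, and also |(log γ_j)′| ≤ 2Z.

Since Σ_i γ_j(s′_i) = 1, some i has γ_j(s′_i) ≤ 1/m. Therefore

$$\gamma_j(t)\le e^{2Z}/m=m^{-4/5}\qquad\text{for all }t\in[0,1].$$

The matrix [γ_j(s_i)] has row sums 1. Lemma 6(a), with M_i = m^{−4/5} and r_i = m^{4/5}, bounds its permanent by exp(−m + m^{1/5}ℓ(m)). Consequently

$$\frac{W(s,z)}{W(s',z)}=\frac{\operatorname{per}[\gamma_j(s_i)]}{\operatorname{per}[\gamma_j(s'_i)]}\,\exp\Big(\sum_i g(s_i)-\sum_i g(s'_i)\Big)\le\exp(Cm^{0.3}). \tag{5}$$

**General z.** Changing a coordinate from 0 to z_j multiplies each of W(s,·) and W(s′,·) by a factor between 1 and e^{z_j}. Their ratio therefore grows by at most e^{|z_j|}.

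Apply (5) after replacing each coordinate with |z_j| > Z by 0. By (2) and the bound |Σκ(s_i) − Σκ(s′_i)| ≤ 1, property (i) holds with

$$H(x)=\exp\Big(Cm^{0.3}+\sum_j|z_j|\,\mathbf 1\{|z_j|>Z\}\Big).$$

Since H is symmetric, its moments under F_λ equal its moments under the product of the laws Po(λ_j;·). By (3), each coordinate contributes to the α-th moment a factor of at most

$$1+e^{-10Z}\,\mathbb E\,e^{(\alpha+10)|z_j|}\le1+C_\alpha/m .$$

This proves (ii). ∎

## 4. Proofs of Theorems 4, 1 and 3

*Proof of Theorem 4.* Let $\tilde P_q$ be the law of the profile when the counts are independent Poisson variables with means λ_i = nq_i. For φ ∈ Φ_n,

$$\tilde P_q(\varphi)=\mathrm{Po}(n;n)\,P_q(\varphi),\qquad \frac1{e\sqrt n}\le \mathrm{Po}(n;n)\le1. \tag{6}$$

Call a symbol *light* if λ_i < 1 and *heavy* otherwise. Let T_q and V_q be the laws of the profiles of the light and heavy symbols. These two profiles are independent and add up to the whole profile, so

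$$\tilde P_q(\varphi)=\sum_\psi T_q(\psi)V_q(\varphi-\psi). \tag{7}$$

Here and below, ψ ranges over profiles of size at most n. Vectors with a negative entry have probability zero.

**Light symbols.** Let x_0 = ⌈log₂ n⌉ + 1. For x > x_0,

$$\sum_{i\text{ light}}\mathrm{Po}(\lambda_i;x)\le n/x!\le2^{-(x-x_0)}.$$

A union bound over the symbols that realize the counts above x_0 gives $T_q(\psi)\le\prod_{x>x_0}2^{-(x-x_0)\psi_x}$. Each of ψ_1,…,ψ_{x_0} takes at most n+1 values. Hence

$$\sum_\psi\sup_qT_q(\psi)^c\le(n+1)^{x_0}\prod_{j\ge1}(1-2^{-cj})^{-1}\le\exp(C_c\log^2n). \tag{8}$$

**Heavy symbols.** For u ≥ 1, let m_u be the number of means in I_u, so that Σu²m_u ≤ n. Let $\lambda^{(u)}\in I_u^{m_u}$ list these means.

The *code* of q consists of the sequence (m_u) and, for each u with m_u > 0, the class of λ^{(u)} from Lemma 7. By both parts of Lemma 5, there are at most exp(Cn^{1/3}) codes.

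Fix a code, and let 𝒞 be the set of distributions with that code. Define a measure on profiles by $V^*(\theta)=\sup_{q\in\mathcal C}V_q(\theta)$.

For q ∈ 𝒞, the law V_q is the image of $\mathbf F_q=\bigotimes_u F_{\lambda^{(u)}}$ under the map from counts to their profile. Let $\mathbf H$ be the product over the cells of the functions H from Lemma 7. Then $\mathbf F_{q'}\le \mathbf H\,\mathbf F_q$ for all q, q′ ∈ 𝒞. Thus, for every set E of profiles and **every** q ∈ 𝒞,

$$V^*(E)\le\mathbb E_{\mathbf F_q}\big[\mathbf H\,\mathbf 1\{\text{profile}\in E\}\big]\le\big(\mathbb E_{\mathbf F_q}\mathbf H^{1/c}\big)^c\,V_q(E)^{1-c}\le e^{C_cn^{1/3}}V_q(E)^{1-c}. \tag{9}$$

The second step is Hölder's inequality. The third uses Lemma 7(ii) and Lemma 5(a).

**Combining the two parts.** Let 𝒞′ = {q ∈ 𝒞 : P_q(S) ≤ δ}. For q ∈ 𝒞′ and any ψ, equations (6) and (7) give T_q(ψ)V_q(S−ψ) ≤ δ. By (9),

$$T_q(\psi)\,V^*(S-\psi)\le e^{C_cn^{1/3}}\,\delta^{1-c}\,T_q(\psi)^c .$$

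Using (7) and then (8),

$$\sum_{\varphi\in S}\sup_{q\in\mathcal C'}\tilde P_q(\varphi)\le\sum_\psi\sup_{q\in\mathcal C'}T_q(\psi)\,V^*(S-\psi)\le e^{C_cn^{1/3}}\delta^{1-c}.$$

Sum over the codes and apply (6). ∎

*Proof of Theorem 1.* Under any p, patterns with the same profile are equally likely. So the sum of sup_p Ψ_p over all patterns equals

$$\Sigma_n=\sum_{\varphi\in\Phi_n}\sup_pP_p(\varphi).$$

Shtarkov's choice Q = (sup_p Ψ_p)/Σ_n gives $\bar R_n\le\hat R_n\le\log\Sigma_n$. Apply Theorem 4 with S = Φ_n, δ = 1 and c = 1/2. ∎

*Proof of Theorem 3.* As in [12, 13], let $S=\{\varphi:\operatorname{dist}(\hat f(\varphi),f(p))\le\varepsilon\}$. Its complement has P_p-probability at most δ.

If q ∈ 𝒫 and dist(f(q), f(p)) > 2ε, then $\hat f$ is more than ε away from f(q) on all of S. Hence P_q(S) ≤ δ. So whenever the plug-in estimate fails at some φ ∈ S,

$$P_p(\varphi)\le\beta^{-1}P_{\hat p(\varphi)}(\varphi)\le\beta^{-1}\sup_{q:\,P_q(S)\le\delta}P_q(\varphi).$$

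Sum over these φ and apply Theorem 4. ∎

## 5. Proof of Theorem 2

### 5.1 The algorithm

We may assume 2 ≤ k ≤ n². The case k = 1 is trivial. If k > n², map the symbols independently and uniformly into n² buckets. Given the sample, this map is injective on the observed symbols with probability at least 1/2. So for every p, some q on n² symbols has P_q(φ) ≥ P_p(φ)/2, and it suffices to take k = n².

List the counts, including zeros, as x_1 ≤ … ≤ x_k. By (6), P_p(φ) is F_{np}(x) times a factor that does not depend on p. It therefore suffices to approximately maximize F_{np}(x).

For a finitely supported probability measure G on [0,∞), put

$$f_G(y)=\int\mathrm{Po}(\lambda;y)\,dG(\lambda),\qquad L(G)=\prod_{j=1}^kf_G(x_j),\qquad L^*=\sup_GL(G).$$

**Step 1: solve the relaxation.** Find G with positive weights on the grid Λ = {1/k, 2/k, …, n} such that L(G) ≥ e^{−4}L*.

**Step 2: form bins of equal mass.** Put

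$$\pi_j(\lambda)=\frac{G(\lambda)\,\mathrm{Po}(\lambda;x_j)}{f_G(x_j)},\qquad w(\lambda)=\sum_j\pi_j(\lambda).$$

The measure w has mass k. For 0 < t ≤ k, let λ(t) be the nondecreasing step function that takes each value λ on an interval of length w(λ). Set

$$B_j(t)=\frac{\pi_j(\lambda(t))}{w(\lambda(t))},\qquad D_{ij}=\int_{i-1}^iB_j(t)\,dt .$$

**Step 3: decode each bin to its centroid.** Set $\hat\lambda_i=\sum_jD_{ij}x_j$ and output $\hat p=\hat\lambda/n$.

The matrix D is positive and doubly stochastic, so $\hat p$ is a positive probability vector.

**Running time.** Step 1 can be carried out through four operations, each of which loses at most 1 in log L.

1. Move atoms above n down to n, and round the other atoms up to Λ. Each Po(λ;x_j) is multiplied by at least e^{−1/k}.
2. Mix in the uniform law on Λ with weight 1/(2k). We may thus restrict to G(λ) ≥ 1/(2k|Λ|).
3. On that polytope, log L is concave, has partial derivatives in [0, 2k²|Λ|], and can be evaluated to polynomially many bits in polynomial time. The ellipsoid method maximizes it to within 1 in polynomial time.
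4. Change each weight by a factor within e^{±1/(2k)} and renormalize, so that the numbers G(λ)e^{−λ} are proportional to known rationals of polynomial length.

Steps 2 and 3 are then exact rational computations of polynomial size.

### 5.2 Local masses

Let 𝒪 be the set of u such that I_u contains some x_j. Then |𝒪| ≤ d+1, and Lemma 5(a) gives |𝒪| ≤ 1 + 8n^{1/3}. Put

$$\mathcal E=\min\{n^{1/3},\,d\log n\},\qquad \rho_u(\mu)=\int e^{-|\sqrt\lambda-u|}\,d\mu(\lambda).$$

**Lemma 8.** If a measure μ on [0,∞) has mass at most n² and ∫λ dμ ≤ 20n, then

$$\sum_{u\in\mathcal O}\log(2+\rho_u(\mu))\le C\mathcal E.$$

*Proof.* Each term is at most log(2+n²). This gives the bound Cd log n. It also shows that the terms with u < 2 log n + 1 contribute O(log² n).

For the other u, the part of μ on [0,1) contributes at most 1 to ρ_u(μ). Let ρ′_u be the contribution of the rest of μ. For y ≥ 1 we have Σ_{u≥1} u²e^{−|y−u|} ≤ Cy², so Σu²ρ′_u ≤ Cn.

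With m_u = ⌊ρ′_u⌋, each remaining term is at most log(4+m_u) ≤ C(1+m_u^{0.3}). Lemma 5(a) and the bound on |𝒪| give a total of at most Cn^{1/3}. ∎

Theorem 2 follows from the next two propositions.

### 5.3 The relaxation is nearly an upper bound

**Proposition 9.** For every distribution p on k symbols, $F_{np}(x)\le e^{C\mathcal E}L^*$.

*Proof.* Let λ = np, let μ be the sum of unit masses at the λ_i, and let A_{ij} = Po(λ_i;x_j). Column j has entries at most M_j = Po(x_j;x_j). Write its sum as r_jM_j. If x_j ∈ I_u, then (1) and the inequality t² ≥ |t| − 1/4 give

$$r_j\le\sum_ie^{-(\sqrt{\lambda_i}-\sqrt{x_j})^2}\le e^{5/4}\rho_u(\mu)\le4\rho_u(\mu).$$

Let ν place mass e⁴ℓ(4ρ_u(μ)) at the point (u+1)², for each u ∈ 𝒪. By Lemma 8, its total mass |ν| is at most Cℰ.

For x_j ∈ I_u, the inequality K(a,b) ≤ (a−b)²/b gives K(x_j,(u+1)²) ≤ 4. Hence ∫Po(·;x_j) dν ≥ M_jℓ(r_j). Lemma 6(a) now yields

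$$\operatorname{per}A\le e^{-k}\prod_j\int\mathrm{Po}(\cdot\,;x_j)\,d(\mu+\nu)\le e^{-k}(k+|\nu|)^kL^*\le k!\,e^{|\nu|}L^*.\qquad∎$$

### 5.4 Centroid decoding loses little

**Proposition 10.** The output of the algorithm satisfies $F_{\hat\lambda}(x)\ge e^{-C\mathcal E}L^*$.

*Proof.* Put μ = kG and h(λ) = Σ_j π_j(λ)x_j/w(λ). Let χ be the sum of unit masses at the x_j.

**(a) Consequences of near-optimality.** By the definition of π_j,

$$\log L(G)=\sum_{j,\lambda}\pi_j(\lambda)\log\frac{G(\lambda)\,\mathrm{Po}(\lambda;x_j)}{\pi_j(\lambda)}. \tag{10}$$

Consider the measure that puts weight w(λ)/k at h(λ) for each λ ∈ Λ. Jensen's inequality applied to its likelihood gives

$$\log L^*\ge\sum_{j,\lambda}\pi_j(\lambda)\log\frac{w(\lambda)\,\mathrm{Po}(h(\lambda);x_j)}{k\,\pi_j(\lambda)} .$$

Subtract (10), and use that w and μ have the same mass:

$$\sum_\lambda K(w(\lambda),\mu(\lambda))+\sum_\lambda w(\lambda)K(h(\lambda),\lambda)\le4. \tag{11}$$

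By (1), b ≤ 2a + 2K(a,b). Since Σw(λ)h(λ) = n, inequality (11) gives Σw(λ)λ ≤ 2n+8. Since λ ≤ n on Λ, it then gives

$$\sum_\lambda\mu(\lambda)\lambda\le2(2n+8)+8n\le20n.$$

So Lemma 8 applies to μ. It also applies to χ.

Next, mix G with a point mass at x_j, giving the point mass weight 1/k. This shows

$$L^*\ge(1-1/k)^{k-1}\,\frac{\mathrm{Po}(x_j;x_j)}{k\,f_G(x_j)}\,L(G).$$

Thus Po(x_j;x_j) ≤ e⁵k f_G(x_j), and by (1),

$$\pi_j(\lambda)\le e^5\,\mu(\lambda)\,e^{-(\sqrt\lambda-\sqrt{x_j})^2}. \tag{12}$$

**(b) Reduction to a quantization loss.** Since Σw log(w/μ) ≥ 0, equation (10) gives

$$\log L(G)\le-k\log k+\int_0^k\sum_jB_j(t)\log\frac{\mathrm{Po}(\lambda(t);x_j)}{B_j(t)}\,dt .$$

Lemma 6(b) gives

$$\log F_{\hat\lambda}(x)\ge-k\log k+\sum_{i,j}D_{ij}\log\frac{\mathrm{Po}(\hat\lambda_i;x_j)}{D_{ij}} .$$

Subtract the second bound from the first. The terms log x_j! cancel, and by concavity $-D_{ij}\log D_{ij}\ge-\int_{i-1}^i B_j\log B_j\,dt$.

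Write λ = λ(t) and h = h(λ(t)), so that $\hat\lambda_i=\int_{i-1}^ih\,dt$. For any a_i > 0 we have $\hat\lambda_i\log\hat\lambda_i-\hat\lambda_i\ge\hat\lambda_i\log a_i-a_i$. Therefore

$$\log\frac{L(G)}{F_{\hat\lambda}(x)}\le\sum_i\int_{i-1}^i\Big(h\log\frac\lambda{a_i}-\lambda+a_i\Big)dt .$$

The integrand equals K(h,λ) + (λ−a_i)²/a_i − K(h,λ²/a_i). By (11), for any choice of positive a_i,

$$\log\frac{L^*}{F_{\hat\lambda}(x)}\le8+\sum_i\int_{i-1}^i\frac{(\lambda(t)-a_i)^2}{a_i}\,dt. \tag{13}$$

**(c) Localization.** Fix u ∈ 𝒪, and let i_0 < j ≤ i_1 be the indices with x_j ∈ I_u. Put J = (i_0,i_1], y(t) = √λ(t) and

$$\Gamma_u=e^9\,(2+\rho_u(\mu))\,(2+\rho_u(\chi)).$$

Writing |·| for Lebesgue measure, we claim that for all r ≥ 0,

$$\big|\{t\in J:\ y(t)\notin[u-r,\,u+1+r]\}\big|\le\Gamma_u\,e^{-r^2/2}. \tag{14}$$

Let Λ⁺ = {λ ∈ Λ : √λ > u+1+r}, and let η be the measure of {t ∈ J : λ(t) ∈ Λ⁺}. If η > 0, monotonicity of λ(t) gives w(Λ⁺) ≥ k − i_1 + η. The indices j > i_1 contribute at most k − i_1 to w(Λ⁺). Hence

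$$\eta\le\sum_{j\le i_1}\pi_j(\Lambda^+).$$

For j ≤ i_1 and λ ∈ Λ⁺, the gap Δ = √λ − √x_j is at least r. It is also at least |√λ−u| + |√x_j−u| − 2. Using Δ² ≥ r²/2 + Δ − 1/2 in (12) and summing, we get

$$\eta\le e^{15/2}\rho_u(\mu)\,\rho_u(\chi)\,e^{-r^2/2}.$$

On the other side, let Λ⁻ = {λ ∈ Λ : √λ < u−r}, and define η in the same way. If η > 0, then w(Λ⁻) ≥ i_0 + η, so $\eta\le\sum_{j>i_0}\pi_j(\Lambda^-)$. The same estimate applies with Δ = √x_j − √λ. Adding the two sides proves (14).

**(d) The loss in one cell.** Let R = √(2 log Γ_u). Let ȳ(t) be the point of the window [u−R, u+1+R] nearest to y(t), and let ζ(t) = |y(t) − ȳ(t)|. By (14),

$$|\{t\in J:\zeta(t)>r\}|\le\Gamma_u\,e^{-(R+r)^2/2}\le e^{-r^2/2}\qquad(r\ge0). \tag{15}$$

For i_0 < i ≤ i_1, let b_i > 0 be the supremum of ȳ on (i−1,i], and let ω_i be its oscillation there. Since ȳ is monotone, Σω_i ≤ 2R+1. Choose a_i = b_i².

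On the i-th bin, |y − b_i| ≤ ω_i + ζ. Also (y + b_i)/b_i ≤ 2 + ζ. Indeed, y > b_i is possible only when y lies above the window, and then y = b_i + ζ with b_i ≥ 1. Consequently

$$\frac{(\lambda(t)-a_i)^2}{a_i}\le(\omega_i+\zeta)^2(2+\zeta)^2 .$$

The part of J where ζ = 0 contributes at most 4Σω_i² ≤ 4(2R+1)² to (13). By (15), the rest of J contributes at most

$$(2R+1)^2\int_{J\cap\{\zeta>0\}}(1+\zeta)^2(2+\zeta)^2\,dt\le C(2R+1)^2 .$$

So J contributes at most C log Γ_u. As u ranges over 𝒪, the intervals J partition (0,k]. By Lemma 8, $\sum_{u\in\mathcal O}\log\Gamma_u\le C\mathcal E$. ∎

Propositions 9 and 10 give $F_{n\hat p}(x)\ge e^{-C\mathcal E}\sup_pF_{np}(x)$. This proves Theorem 2. ∎

## 6. What remains open

We have not determined the leading constant in Theorem 1. Theorem 2 comes with no hardness result, so better polynomial-time approximations may exist. The exponent n^{1/3} in Theorem 4 is optimal, by the case S = Φ_n and the lower bound of [2]. For Theorem 3, the lower bound of [14] matches our exponent only up to a factor n^{o(1)}.
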